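\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf 1}
\newcommand{\rr}{\mathfrak r}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\ent}{\mathbf H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[An explicit spectral gap for damped waves]{An explicit spectral gap for damped waves\\ on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the damped wave equation on a compact hyperbolic surface has an essential
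spectral gap given by an explicit formula in terms of topological pressure. The gap is
positive for every nonzero damping. For weak damping it is asymptotically at least half
the mean damping, which is optimal up to a factor of two. The proof rests on a sharp
uncertainty principle for the weights obtained by integrating the damping along geodesics.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\HH^2$ be a compact connected oriented hyperbolic surface and let
$a\in C^\infty(M;[0,\infty))$. The damped wave equation
\begin{equation}\label{e:dwe}
(\partial_t^2-\Delta+2a\partial_t)v=0
\end{equation}
has the solution $v=e^{-i\tau t}u$ exactly when $P(\tau)u=0$, where
$$
P(\tau):=-\Delta-\tau^2-2i\tau a .
$$
If this happens for some $u\neq0$, we call $\tau$ an \emph{eigenvalue}. The eigenvalues
form a discrete subset of $\{\Im\tau\le0\}$. An \emph{essential spectral gap} is a number
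$\beta$ such that only finitely many of them satisfy $\Im\tau\ge-\beta$.

Let $\varphi_t$ be the geodesic flow on $S^*M$, let $\mu_L$ be the Liouville probability
measure, and put $S_ta:=\int_0^ta\circ\varphi_s\,ds$. Three classical decay rates are
attached to~$a$:
$$
a_-:=\lim_{t\to\infty}\frac{\min S_ta}{t},\qquad
\rr(a):=-\lim_{t\to\infty}\frac1{2t}\log\int e^{-2S_ta}\,d\mu_L,\qquad
\bar a:=\int a\,d\mu_L .
$$
They satisfy $a_-\le\rr(a)\le\bar a$. By the volume lemma of Bowen--Ruelle~\cite{BR},
$-2\rr(a)$ is the topological pressure of $-2a-1$. That is,
\begin{equation}\label{e:var}
\rr(a)=\min_\mu\Big(\int a\,d\mu+\frac{1-h(\mu)}2\Big),
\end{equation}
where $\mu$ runs over invariant probability measures and $h(\mu)$ is the entropy. We prove
the following.

\begin{theorem}\label{t:gap}
Every number
\begin{equation}\label{e:gap}
\beta<\beta(a):=\sup_{0<\nu\le1}\frac{a_-+\rr(\nu a)}{1+\nu}
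\end{equation}
is an essential spectral gap. Moreover, there is a constant $C$ such that
$\|P(\tau)^{-1}\|_{L^2\to L^2}\le|\tau|^C$ when $|\Re\tau|\ge C$ and $-\beta\le\Im\tau\le1$.
\end{theorem}

Entropy is upper semicontinuous and $\mu_L$ is the only measure of entropy~1. Thus
\eqref{e:var} has the following consequences.
\begin{itemize}
\item Taking $\nu=1$ gives $\beta(a)\ge\frac12(a_-+\rr(a))$. This is strictly larger than
$a_-$ whenever $a_-<\bar a$, and it is positive whenever $a\not\equiv0$.
\item As $\epsilon\to0$ we have $\beta(\epsilon a)\ge\frac\epsilon2(a_-+\bar a)-o(\epsilon)$.
By Sj\"ostrand~\cite{Sj}, almost all eigenvalues for the damping $\epsilon a$ have imaginary
part tending to $-\epsilon\bar a$. So for weak damping \eqref{e:gap} is optimal up to a
factor of two.
\item Suppose that the set of geodesics contained in $\{a=0\}$ is nonempty and has
topological entropy~$\delta$. As $R\to\infty$, both $\rr(Ra)$ and $\beta(Ra)$ tend to
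$\frac12(1-\delta)$; take $\nu=R^{-1/2}$.
\end{itemize}
The analogue for damped waves of the conjecture of Jakobson--Naud~\cite{JN} would be a gap
of size $\rr(a)$. Theorem~\ref{t:gap} gives at least half of this value for every~$a$, and
all of it in the last limit above. We do not prove the gap $\rr(a)$ itself.

\subsection{A sharp uncertainty principle}

Let $G=\operatorname{PSL}(2,\mathbb R)$ act on the upper half-plane, and lift $a$ to a
$\Gamma$-invariant function. For $\omega\in G$, $x\in\mathbb R$ and an integer $n\ge0$, put
\begin{equation}\label{e:w}
w_n(\omega,x):=\exp\Big(-\int_0^{n\log2}a\big(\omega(x+ie^{-s})\big)\,ds\Big).
\end{equation}
This is the damping along the geodesics that leave a horocycle orthogonally. We write
$w_n'$ for the weight built in the same way from a second function
$a'\in C^\infty(M;[0,\infty))$, and we put $\DD_n:=2^{-n}\mathbb Z\cap[0,1)$.
Theorem~\ref{t:gap} is deduced from the next estimate.

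\begin{theorem}\label{t:up}
Let $\Theta\in C^\infty([0,2]^2;\mathbb R)$ satisfy $\partial_x\partial_y\Theta\ne0$, and put
$$
r_0:=\min\big(a_-+\rr(a'),\ a'_-+\rr(a)\big).
$$
For each $\epsilon>0$ there is $C$ such that for all $\omega,\omega'\in G$, $N\ge1$ and
$\lambda\in[2^N,2^{N+1}]$, the matrix
$$
2^{-N/2}\,w_N(\omega,x)\,e^{i\lambda\Theta(x,y)}\,w'_N(\omega',y),\qquad x,y\in\DD_N,
$$
has operator norm at most $C2^{-(r_0-\epsilon)N}$.
\end{theorem}

The largest norm of a single row or column, over all $\omega,\omega'$, is
$2^{-r_0N+o(N)}$. So the exponent $r_0$ cannot be improved.

The reduction of Theorem~\ref{t:gap} to Theorem~\ref{t:up} is carried out in~\S\ref{s:red},
and Theorem~\ref{t:up} is proved in~\S\ref{s:up}. The mechanism is as follows. The matrix
factors into two matrices of half the depth, and a suitable Schatten norm is
submultiplicative. The affine coordinates on two nearby horocycles differ by a M\"obius map,
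and this inserts a phase between the two factors. If the norm were exponentially larger than
the row and column norms, a fourth moment computation would show that averaging over such
phases gives a strict gain. An entropy argument shows that an extremal configuration must
contain such an average, which is a contradiction.

\subsection{Earlier work}

The table lists the known essential spectral gaps, specialized to hyperbolic surfaces. Each
explicit entry means that every smaller number is a gap.
\smallskip
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|}
\hline
Paper & Assumption & Gap\\
\hline\hline
Lebeau \cite{Le} & none & $a_-$\\
\hline
Schenck \cite{Sc} & none & $\min_\mu\big(\int a\,d\mu+\frac12-h(\mu)\big)$\\
\hline
Nonnenmacher \cite{No} & least damped set has entropy $<\frac12$ & larger than $a_-$\\
\hline
Jin \cite{Ji} & $a\not\equiv0$ & positive\\
\hline
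Theorem~\ref{t:gap} & none & $\beta(a)$\\
\hline
\end{tabular}
\end{center}
\smallskip
Lebeau's number vanishes as soon as one geodesic is undamped. Schenck's number is negative
for weak damping, and it is at most $\frac12-\delta$ in the notation above; for some dampings
it may exceed $\beta(a)$. Jin's theorem was extended to variable curvature by
Dyatlov--Jin--Nonnenmacher~\cite{DJN}. Both papers use the fractal uncertainty principle of
Bourgain--Dyatlov~\cite{BD} and give no formula for the gap. Anantharaman~\cite{An} bounded
the number of eigenvalues far from the line $\Im\tau=-\bar a$.

Several ingredients below adapt known ideas. The passage from a spectral gap to an
uncertainty principle with phase $\log|x-y|$ is due to Dyatlov--Zahl~\cite{DZ}. They also
estimated the norm by a fourth moment, and Cohen--Dyatlov~\cite{CD} combined a fourth moment
with a family of projections coming from nonlinearity. Lemma~\ref{l:split} is a form of the
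submultiplicativity in Dyatlov--Jin~\cite{DJ1}, and Lemma~\ref{l:mult} uses Dolgopyat's
method in the manner of~\cite{DJ2}. Determining a subadditive exponent by a strict gain from
fine scales is the scheme of Shmerkin~\cite{Sh}. The shearing of nearby horocycles is the
mechanism of Ratner~\cite{Ra} and Lindenstrauss~\cite{Li}, and our choice of scale is an
entropy decrement argument in the sense of Tao~\cite{Ta}.

\section{Preliminaries}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Constants and
$o(\cdot)$ terms are always uniform in $\omega,\omega'$. For $x\in[0,1)$ let
$x^{[k]}:=2^{-k}\lfloor2^kx\rfloor$.

\subsection{Weights}

For $\omega\in G$ define the \emph{zoom} $\omega\cdot(x,n)\in G$ as the map
$\xi\mapsto\omega(x+2^{-n}\xi)$. The function $a$ is Lipschitz, and two geodesic segments
whose endpoints are a bounded distance apart are exponentially close away from their ends.
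Hence
\begin{align}
\label{e:w1}
w_{n+m}(\omega,x+2^{-n}x')&\asymp w_n(\omega,x)\,w_m(\omega\cdot(x,n),x')
&&\text{for bounded }x',\\
\label{e:w2}
w_n(\omega\kappa,x)&\asymp w_n(\omega,\hat x)
&&\text{if }|\kappa(x)-\hat x|\lesssim2^{-n},
\end{align}
where in \eqref{e:w2} the elements $\kappa\in G$ and $x,\hat x\in\mathbb R$ stay in compact
sets. Moreover,
\begin{equation}\label{e:w3}
w_n(\omega,x)\le2^{-a_-n+o(n)},\qquad
2^{-n}\sum_{x\in\DD_n}w_n(\omega,x)^2\le2^{-2\rr(a)n+o(n)}.
\end{equation}
For the second bound, thicken the unit horocycle arc by a fixed amount in the weak stable
direction. By \eqref{e:w2} the left side is comparable to the integral of
$\exp(-2S_{n\log2}a)$ over the resulting box, and this box covers $S^*M$ with bounded
multiplicity.

\subsection{Matrices}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for the Schatten norm. Functions
are identified with diagonal matrices. For matrices with the same index sets, $\mathsf M\prec
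\mathsf M'$ means that $\mathsf M=\sum_jc_jD_j\mathsf M'D'_j$, where $D_j,D'_j$ are diagonal
of norm at most~1 and $\sum|c_j|\le C$. This implies
$$
\|\one_X\mathsf M\one_Y\|_q\le C\|\one_X\mathsf M'\one_Y\|_q
\quad\text{for all sets }X,Y\text{ and all }1\le q\le\infty .
$$
We have $\mathsf M\prec\mathsf M'$ when $\mathsf M(x,y)$ is $\mathsf M'(x,y)$ times one of
the following:
\begin{itemize}
\item a bounded function of $x$ alone or of $y$ alone;
\item $e^{i\alpha(x)\alpha'(y)}$, with $C=\exp(\sup|\alpha|\sup|\alpha'|)$, by Taylor series;
\item $F(\alpha(x),\alpha'(y))$, where $\alpha,\alpha'$ take values in fixed cubes and $F$ is
smooth with bounded derivatives, by Fourier series.
\end{itemize}

\begin{lemma}\label{l:split}
Let $N=n_1+\dots+n_k$ and $N_i=n_1+\dots+n_i$. Let $\Phi\in C^\infty([0,2]^2;\mathbb R)$ be
such that $2^{-N}\partial_x\partial_y\Phi$ lies in a fixed bounded subset of $C^\infty$. For
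$x,y\in\DD_N$ put $x_i=x^{[N_i]}$ and $y_i=y^{[N-N_{i-1}]}$. Then
$$
\big(2^{-N/2}w_N(\omega,x)e^{i\Phi(x,y)}w'_N(\omega',y)\big)_{x,y}
\ \prec\ \mathsf M_kD_{k-1}\mathsf M_{k-1}\cdots D_1\mathsf M_1
$$
with constant $C^k$. Here the $D_i$ are diagonal unitaries, and $\mathsf M_i$ maps functions
of $(x_{i-1},y_i)$ to functions of $(x_i,y_{i+1})$. It is the direct sum over
$(x_{i-1},y_{i+1})$ of the matrices
\begin{equation}\label{e:block}
2^{-n_i/2}\,w_{n_i}\big(\omega\cdot(x_{i-1},N_{i-1}),x'\big)\,e^{i\Phi(x_i,y_i)}\,
w'_{n_i}\big(\omega'\cdot(y_{i+1},N-N_i),y'\big),
\end{equation}
where $x',y'\in\DD_{n_i}$, $x_i=x_{i-1}+2^{-N_{i-1}}x'$ and $y_i=y_{i+1}+2^{N_i-N}y'$.
\end{lemma}

\begin{proof}
The weights factor by \eqref{e:w1}. For the phase, note that $x_k=x$ and $y_1=y$, and use the
telescoping identity
\begin{equation}\label{e:tel}
\Phi(x_k,y_1)=\sum_{i\le k}\Phi(x_i,y_i)-\sum_{i<k}\Phi(x_i,y_{i+1})
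+\sum_{i<k}\int_{x_i}^{x_k}\!\int_{y_{i+1}}^{y_i}\partial_x\partial_y\Phi .
\end{equation}
The first sum gives the $\mathsf M_i$ and the second gives the $D_i$. The $i$-th integral is a
smooth function, with bounded derivatives, of the four variables $x_i$, $2^{N_i}(x-x_i)$,
$y_{i+1}$, $2^{N-N_i}(y_i-y_{i+1})$ in $[0,1]$. Removing it costs a constant.
\end{proof}

The next lemma handles products of two factors of this kind.

\begin{lemma}\label{l:prod}
Fix $q\ge4$ and $L>0$. Let $A=\bigoplus_{x\in X}A_x$ and $B=\bigoplus_{y\in Y}B_y$, where
each $A_x$ has columns indexed by $Y$ and each $B_y$ has rows indexed by $X$. Suppose that
all dimensions and norms are $2^{O(n)}$ and that
$$
\|\one_{X'}B_y\|_q^q\le Z\,\#X'\quad\text{for all }y\in Y,\ X'\subset X.
$$
Then there are $n^{O(1)}$ quadruples $(\sigma,\sigma',P,Q)$, with $\sigma,\sigma'>0$ and
nonzero orthogonal projections $P=\bigoplus P_x$, $Q=\bigoplus Q_y$ on $\ell^2(X\times Y)$,
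such that:
\begin{enumerate}
\item $\|ADB\|_q\le\sum\sigma\sigma'\|PDQ\|_q+2^{-Ln}$ for every diagonal unitary $D$;
\item $(\sigma\sigma')^q\tr(PQ)\le4^{q+1}Z\sum_x\|A_x\|_q^q$;
\item $\|mP_x\|\le2\|A_xm\|/\sigma$ and $\|mQ_y\|\le2\|mB_y\|/\sigma'$ for every diagonal $m$.
\end{enumerate}
In particular,
\begin{equation}\label{e:prod}
\|ADB\|_q^q\le2^{o(n)}Z\sum_x\|A_x\|_q^q+2^{-Ln}.
\end{equation}
\end{lemma}

\begin{proof}
For each $y$ define sets $X=X_0\supset X_1\supset\cdots$ as follows. Put
$B_y^j=\one_{X_j}B_y$, and let $X_{j+1}$ consist of the $x\in X_j$ at which the diagonal entry
of $(B^j_yB^{j*}_y)^{q/2}$ exceeds $2Z$. The hypothesis gives $\#X_{j+1}\le\frac12\#X_j$, so
the process stops after $O(n)$ steps. Let $E_j$ be the set of $(x,y)$ with
$x\in X_j\setminus X_{j+1}$, and let $A^j=A\one_{E_j}$. Then $ADB=\sum_jA^jDB^j$.

For dyadic $\sigma,\sigma'$ let $P$ and $Q$ be the spectral projections of
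$(A^{j*}A^j)^{1/2}$ and $(B^jB^{j*})^{1/2}$ to $(\sigma/2,\sigma]$ and $(\sigma'/2,\sigma']$.
Discarding singular values below $2^{-Cn}$, with $C$ large, gives~(1). The projection $P$ is
supported in $E_j$, and on that set $Q_y(x,x)\le(2/\sigma')^q\cdot2Z$. Since
$$
\tr(PQ)=\sum_{x,y}P_x(y,y)Q_y(x,x),\qquad \tr P\le(2/\sigma)^q\sum_x\|A_x\|_q^q,
$$
we get~(2). Next, $P_x=RA_x^j$ and $Q_y=B_y^jR'$ with $\|R\|\le2/\sigma$ and
$\|R'\|\le2/\sigma'$, which gives~(3). Finally, $PDQ$ is a contraction, so
\begin{equation}\label{e:q4}
\|PDQ\|_q^q\le\|PDQ\|_4^4\le\|PDQ\|_2^2=\tr(PQ),
\end{equation}
and \eqref{e:prod} follows.
\end{proof}

We always take $L$ so large that the term $2^{-Ln}$ is negligible, and we omit it.

\subsection{Pigeonholing}

Consider a set of leaves of a rooted tree of depth $m$, and the subtree which it spans. The
set is \emph{homogeneous} if at each depth either all nodes of this subtree have at least
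three children, or all have at most two. In the first case we say that it \emph{branches}
at that depth.

\begin{lemma}\label{l:pigeon}
\begin{enumerate}
\item Every set $Y$ of leaves has a homogeneous subset of size at least $2^{-m}\#Y$. It is a
disjoint union of at most $2^m(1+\log\#Y)$ homogeneous sets.
\item Let $\#X\le2^N$, and let $R$ partitions of $X$ be given. Then $X$ is a disjoint union
of $N^{O_R(1)}$ sets, on each of which every given partition has nonempty atoms of equal size
up to a factor $N^{O_R(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Go from the leaves to the root, and at each depth keep the type of node which carries
more leaves. This removes whole subtrees, so it does not affect the depths already treated.
Then repeat with the remaining leaves.

(2) This type of statement is due to~\cite{ANSTV}. By pigeonholing, there are numbers $A_i$ and
a subset of proportion $\vartheta\ge(N+1)^{-R}$ which meets only atoms of the $i$-th partition
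of size in $[A_i,2A_i)$, for every $i$. Repeatedly delete from this subset any atom of the
$i$-th partition in which fewer than $\vartheta A_i/(2R)$ points remain. At most
$\frac\vartheta2\#X$ points are deleted, and what is left has the required property. Then
repeat with the complement.
\end{proof}

\section{Reduction to the uncertainty principle}\label{s:red}

In this section we assume Theorem~\ref{t:up} and prove Theorem~\ref{t:gap}.

\subsection{Plane wave expansions}

We use the disc model, with center $o$, and regard elements of $G$ in \eqref{e:w} as
isometries from the half-plane to the disc. For $z\in\HH^2$ and $y\in\mathbb S^1$ let
$$
\rho(z,y):=\log\frac{|z-y|^2}{1-|z|^2}
$$
be the Busemann function. We use the Helgason transform~\cite[Introduction, \S4]{He}. With
$\hat f(\eta,y)=\int f(z)e^{(-i\eta-1/2)\rho(z,y)}dz$ and
$d\mathfrak m=c\,\eta\tanh(\pi\eta)\,d\eta\,dy$ on $(0,\infty)\times\mathbb S^1$, it satisfies
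\begin{equation}\label{e:helg}
f(z)=\int\hat f(\eta,y)e^{(i\eta-1/2)\rho(z,y)}\,d\mathfrak m,\qquad
\|f\|_{L^2}=\|\hat f\|_{L^2(\mathfrak m)},
\end{equation}
and it turns $-\Delta$ into multiplication by $\eta^2+\frac14$.

Fix $\psi_0\in C_c^\infty(\HH^2)$ with $\sum_{\gamma\in\Gamma}\psi_0\circ\gamma=1$, and a
ball $\mathcal O$ containing its support. Partition the circle into finitely many arcs
$\omega_i([0,1))$. We take the arcs $\omega_i([0,2])$ so short that, if two of them
intersect, no geodesic joining them meets the closure of~$\mathcal O$.

Let $\lambda$ be large, define $N$ by $2^N\le\lambda<2^{N+1}$, and put $t:=N\log2$. Let
$(y_j)$ list the points $\omega_i(x)$, $x\in\DD_N$; their spacing is $\asymp\lambda^{-1}$. Let
$W(z,y,s)$ be $\exp(-\int a)$, where the integral is over the first $s$ units of the ray from
$z$ to~$y$, and put $W(y):=W(o,y,t)$. As in \eqref{e:w2},
\begin{equation}\label{e:W}
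W(\omega_i(x))\asymp w_N(\omega_i,x),\qquad
W(y)\lesssim(1+\lambda|y-y'|)^C\,W(y').
\end{equation}

\begin{definition}
Let $0<\nu\le1$. A function $f$, depending on $\lambda$, has \emph{$\nu$-size $A$} on a ball
if on that ball $f=\sum_je^{i\lambda\rho(\cdot,y_j)}G_j$, where for every $k$
$$
\sum_jW(y_j)^{-2\nu}\|G_j\|_{C^k}^2\le\lambda^{o(1)}A^2 .
$$
\end{definition}

Moving a point $y_j$ by $O(\lambda^{-1})$ only multiplies $G_j$ by a function with bounded
derivatives.

Let $\mathcal U(s)$ be the solution semigroup of \eqref{e:dwe} on $H^1(M)\times L^2(M)$; its
norm is at most $Ce^{Cs}$. Fix a nonzero function $\chi\in C_c^\infty((0,1);[0,\infty))$ and put
$$
F:=\int\chi(s)e^{i\lambda s}\,\mathcal U(s)\,ds .
$$

\begin{lemma}\label{l:wkb}
Fix a ball in $\HH^2$ and $K>0$. Let $(v_0,v_1)=\mathcal U(t)FU$, lifted to $\HH^2$. Up to
errors of $L^2$ norm $O(\lambda^{-K})\|U\|$, both $\lambda v_0$ and $v_1$ have $1$-size $\|U\|$
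on that ball.
\end{lemma}

\begin{proof}
1. The data $U$ are the periodization of $(f_0,f_1)=\psi_0U$. Expand $f_0,f_1$ by
\eqref{e:helg} and multiply by a cutoff $\psi\in C_c^\infty$ equal to 1 on $\supp\psi_0$. For
the part $\eta\le\lambda^{1/2}$, each time derivative of the solution costs
$O(\lambda^{1/2})$. Integration by parts in $s$ shows that $F$ makes this part
$O(\lambda^{-\infty})\|U\|$.

For $\eta\ge\lambda^{1/2}$ put $\psi_y=\psi e^{-\rho(\cdot,y)/2}$. By geometric optics, the
data $(\eta^{-1}\psi_ye^{i\eta\rho},0)$ and $(0,\psi_ye^{i\eta\rho})$ agree, up to any power of
$\eta^{-1}$, with the Cauchy data of approximate solutions
$$
\eta^{-1}e^{i\eta(\rho-s)}b(s,z,y)+\eta^{-1}e^{i\eta(\rho+s)}b^-(s,z,y).
$$
Here $b,b^-$ are polynomials in $\eta^{-1}$ with smooth coefficients, supported in $\supp\psi$
at $s=0$. The second term is needed only for $0\le s\le1$, because $F$ removes it by
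integration by parts. We now follow the first term up to time $t+1$.

\smallskip\noindent
2. Identify $(z,y)$ with the unit vector at $z$ pointing away from $y$. Let $H_0$ generate the
geodesic flow and $H_u,H_s$ the horocycle flows, with $H_u$ preserving $y$. Then
$[H_0,H_u]=-H_u$ and $[H_0,H_s]=H_s$. For fixed $y$ we have $\Delta=H_0^2+H_0+H_u^2$,
$H_0\rho=1$ and $H_u\rho=0$. The equations for $b=\sum\eta^{-j}b_j$ are therefore
$$
\mathcal Lb_0=0,\qquad 2i\mathcal Lb_{j+1}=(\partial_s^2-\Delta+2a\partial_s)b_j,\qquad
\mathcal L:=\partial_s+H_0+\tfrac12+a .
$$
Let $\mathcal D$ be a monomial in $\partial_s,H_0,H_u,H_s$ with $k$ factors $H_u$ and $l$
factors $H_s$. Then $(\mathcal L+k-l)\mathcal D=\mathcal D\mathcal L+[a,\mathcal D]$. The last
commutator is a combination, with bounded coefficients, of shorter monomials with at most $l$
factors $H_s$. Integrating along the flow, we get by induction on $j$ and on the length of
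$\mathcal D$
$$
|\mathcal Db_j|\lesssim(1+s)^Ce^{(l-1/2)s}\,W(z,y,s).
$$
Also, $b=0$ unless the ray from $z$ to $y$ lies in $\supp\psi$ at time $s$. In that case
$\rho=s+O(1)$ and $|z-y|\gtrsim1$. For fixed $z$, the field $\partial_y$ is $e^{-\rho}$ times
the generator of rotations, which is a combination of $H_u$ and $H_s$. Hence all derivatives
of $b$ in $s,z,y$ are $O((1+s)^Ce^{-s/2}W(z,y,s))$, where $z$-derivatives are measured in the
hyperbolic metric.

The remainders are $O(e^{Ct}\eta^{-K'})$ with $K'$ as large as we like, also after
periodization, so they contribute $O(\lambda^{-K})\|U\|$. Integrate against
$\chi(s)e^{i\lambda s}$ and absorb $e^{i(\eta-\lambda)\rho}$ into the amplitude. We find that
$v_0(z)$ is, up to the allowed error, a sum of two terms
\begin{equation}\label{e:v0}
\sum_{\gamma\in\Gamma}\int_{\eta\ge\lambda^{1/2}}\eta^{-1}g(\eta,y)\,
e^{i\lambda\rho(\gamma z,y)}\,\tilde b_\eta(\gamma z,y)\,d\mathfrak m,\qquad
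\|g\|_{L^2(\mathfrak m)}\lesssim\|U\| .
\end{equation}
All derivatives of $\tilde b_\eta(z,y)$ are
$O\big(t^C\lambda^{-1/2}\langle\eta-\lambda\rangle^{-2}W(z,y,t)\big)$. The same holds for $v_1$
without the factor $\eta^{-1}$.

\smallskip\noindent
3. Let $z$ lie in the fixed ball. Only elements with $d(o,\gamma o)=t+O(1)$ contribute to
\eqref{e:v0}. Let $x_\gamma$ and $y_\gamma$ be the directions of $\gamma o$ and $\gamma^{-1}o$.
Each arc of length $\lambda^{-1}$ contains $O(1)$ of the $x_\gamma$ and $O(1)$ of the
$y_\gamma$. On the support of the integrand we have $|x_\gamma-y|\gtrsim1$ and
$W(\gamma z,y,t)\asymp W(y_\gamma)$, and $\gamma^{-1}y-y_\gamma$ is $O(\lambda^{-1})$ with all
its $y$-derivatives. Since $\rho(\gamma z,y)=\rho(\gamma o,y)+\rho(z,\gamma^{-1}y)$, it
follows that
$$
\lambda\rho(\gamma z,y)=\lambda\rho(z,y_\gamma)+2\lambda\log|x_\gamma-y|+c_\gamma+O_{C^\infty}(1)
$$
with $c_\gamma$ a real constant. So for fixed $\eta$, the $y$-integral in the $\gamma$-th term
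is $\eta^{-1}e^{i\lambda\rho(z,y_\gamma)}G_\gamma(z)$, and each derivative of $G_\gamma$, at any
point, has the form
$$
t^C\lambda^{-1/2}\langle\eta-\lambda\rangle^{-2}W(y_\gamma)\int g(\eta,y)\,e_\gamma(y)\,dy,
\qquad e_\gamma(y)=|x_\gamma-y|^{2i\lambda}A_\gamma(y).
$$
Here the $A_\gamma$ are bounded in $C^\infty$ and supported in $|x_\gamma-y|\gtrsim1$. On the
common support of $A_\gamma$ and $A_{\gamma'}$, the function
$\log|x_\gamma-y|-\log|x_{\gamma'}-y|$ has first derivative $\asymp|x_\gamma-x_{\gamma'}|$ in
absolute value and higher derivatives $O(|x_\gamma-x_{\gamma'}|)$. Thus
$$
|\langle e_\gamma,e_{\gamma'}\rangle|\lesssim(1+\lambda|x_\gamma-x_{\gamma'}|)^{-2},
$$
and Schur's test gives $\sum_\gamma|\int ge_\gamma\,dy|^2\lesssim\|g(\eta,\cdot)\|_{L^2}^2$. So
the sum over $\gamma$ has $1$-size
$\eta^{-1}\lambda^{-1/2}\langle\eta-\lambda\rangle^{-2}\|g(\eta,\cdot)\|_{L^2}$. Integrating in
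$\eta$ and using Cauchy--Schwarz, we see that $v_0$ has $1$-size $\lambda^{-1}\|U\|$. In the same
way $v_1$ has $1$-size $\|U\|$.
\end{proof}

\begin{lemma}\label{l:interp}
Suppose that on a ball containing the closure of $\mathcal O$, the function $f$ has $1$-size $A$
and $L^2$ norm $O(1)$. Then $f$ has $\nu$-size $A^\nu$ on $\mathcal O$ for each $0<\nu\le1$.
\end{lemma}

\begin{proof}
Multiply $f$ by a cutoff equal to 1 on $\mathcal O$ and supported in the larger ball. The phase
$\lambda\rho(z,y_j)-\eta\rho(z,y)$ has $z$-gradient of size
$\asymp|\eta-\lambda|+\lambda|y-y_j|$, and its higher derivatives are no larger. Hence for
every~$k$
$$
|\hat f(\eta,y)|\lesssim\sum_j\|G_j\|_{C^k}\big(1+|\eta-\lambda|+\lambda|y-y_j|\big)^{-k}.
$$
By \eqref{e:W} and Schur's test,
$\|\langle\eta-\lambda\rangle^kW^{-1}\hat f\|_{L^2(\mathfrak m)}\le\lambda^{o(1)}A$ for
every~$k$. Since $\|\hat f\|_{L^2(\mathfrak m)}\lesssim1$, H\"older's inequality gives
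\begin{equation}\label{e:holder}
\|\langle\eta-\lambda\rangle^kW^{-\nu}\hat f\|_{L^2(\mathfrak m)}\le\lambda^{o(1)}A^\nu
\quad\text{for every }k .
\end{equation}
Split the circle into arcs $I_j\ni y_j$ of length $\asymp\lambda^{-1}$. Write the part of the
inversion formula \eqref{e:helg} with $y\in I_j$ as $e^{i\lambda\rho(z,y_j)}\widetilde G_j(z)$.
By Cauchy--Schwarz,
$$
\|\widetilde G_j\|^2_{C^k(\mathcal O)}\lesssim
\int_{y\in I_j}\langle\eta-\lambda\rangle^{2k+4}|\hat f|^2\,d\mathfrak m .
$$
The lemma now follows from \eqref{e:holder}.
\end{proof}

\begin{lemma}\label{l:pair}
If $f$ has $1$-size $A$ and $f'$ has $\nu$-size $A'$ on $\mathcal O$, then
$$
\Big|\int\psi_0ff'\,dz\Big|\le\lambda^{-a_--\rr(\nu a)+o(1)}AA' .
$$
\end{lemma}

\begin{proof}
Cut off the amplitudes of $f,f'$ inside $\mathcal O$ and expand them in Fourier series in the
disc coordinates. The coefficients decay rapidly in the weighted $\ell^2$ norms. So it
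suffices to bound the norm of the matrix $W(y_j)\mathcal K(y_j,y_{j'})W(y_{j'})^\nu$, where
$$
\mathcal K(x,y)=\int\psi(z)e^{i\lambda(\rho(z,x)+\rho(z,y))}\,dz,\qquad\psi\in C_c^\infty(\mathcal O),
$$
by $\lambda^{-a_--\rr(\nu a)+o(1)}$ times a $C^k$ norm of $\psi$. We treat each pair of arcs
separately. Let $d(z)$ be the distance from $z$ to the geodesic joining $x$ and~$y$. Then
$$
\rho(z,x)+\rho(z,y)=2\log(|x-y|/2)+2\log\cosh d(z).
$$
If the arcs $\omega_i([0,2])$ and $\omega_{i'}([0,2])$ intersect, the phase has no critical point
on $\mathcal O$, and $\mathcal K=O(\lambda^{-\infty})$. Otherwise stationary phase across the
geodesic gives $\mathcal K=\lambda^{-1/2}|x-y|^{2i\lambda}k(x,y)$ with $k$ bounded in $C^\infty$.
By \eqref{e:W}, our matrix is then $\prec$ the matrix in Theorem~\ref{t:up} with $a'=\nu a$ and
$\Theta(x,y)=2\log|\omega_i(x)-\omega_{i'}(y)|$. Finally, the definition of $\rr$ gives
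$\rr(a)\ge\rr(\nu a)+(1-\nu)a_-$, so that $r_0=a_-+\rr(\nu a)$.
\end{proof}

\subsection{Proof of the reduction}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Choose $\nu$ with $(1+\nu)\beta<a_-+\rr(\nu a)$. The operator $P(\tau)$ is Fredholm of index
zero, and complex conjugation exchanges $\tau$ and $-\bar\tau$. So if the resolvent bound
fails, there is a sequence of $\tau=\lambda-i\beta'$ and $u$ with
$$
\lambda\to+\infty,\qquad -1\le\beta'\le\beta,\qquad \|u\|_{L^2}=1,\qquad
\|P(\tau)u\|_{L^2}=O(\lambda^{-\infty}).
$$
Put $U=(u,-i\tau u)$, so that $\|U\|\lesssim\lambda$. By Duhamel's formula,
\begin{equation}\label{e:eig}
\mathcal U(t)FU=cU+O(\lambda^{-\infty}),\qquad|c|\asymp\lambda^{-\beta'}.
\end{equation}
Fix a large $K$. By \eqref{e:eig} and Lemma~\ref{l:wkb}, $u$ has $1$-size $\lambda^{\beta'}$ up
to an error $O(\lambda^{-K})$. By Lemma~\ref{l:interp} it has $\nu$-size $\lambda^{\nu\beta'}$
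on $\mathcal O$, up to the same error.

Define the bilinear form
$$
[(v_0,v_1),(v'_0,v'_1)]:=\int_M(v_1v'_0+v_0v'_1+2av_0v'_0).
$$
By \eqref{e:dwe}, $[\mathcal U(s)U,\mathcal U(s'-s)U']$ does not depend on $s$. So $\mathcal U(t)F$
is symmetric for this form. Take $U'=(0,\bar u)$, for which $\|U'\|=1$ and $[U,U']=1$. Then
$$
c+O(\lambda^{-\infty})=[\mathcal U(t)FU,U']=[U,\mathcal U(t)FU'].
$$
Apply Lemma~\ref{l:wkb} to $U'$, and Lemma~\ref{l:pair} to the three terms on the right. This
gives
$$
\lambda^{-\beta'}\le\lambda^{\nu\beta'-a_--\rr(\nu a)+o(1)},
$$
which contradicts the choice of $\nu$. So the resolvent bound holds, and it implies that $\beta$
is an essential spectral gap.
\end{proof}

\section{Proof of the uncertainty principle}\label{s:up}

\subsection{Reduction to linear phases}

Fix $\theta_0\ge1$. For $p=(\omega,\omega',\theta)$ with $\theta_0^{-1}\le|\theta|\le\theta_0$, put
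$$
T_n^p(x,y):=2^{-n/2}w_n(\omega,x)\,e^{i\theta2^nxy}\,w'_n(\omega',y),\qquad x,y\in\DD_n .
$$

\begin{proposition}\label{p:lin}
We have $\sup_p\|T_n^p\|\le2^{-r_0n+o(n)}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:up}]
Fix a large $k$. Apply Lemma~\ref{l:split} with $\Phi=\lambda\Theta$,
$n_2=\dots=n_k=n:=\lfloor N/k\rfloor$ and $n_1=N-(k-1)n$. For $1<i<k$, both $x_i$ and $y_i$
in \eqref{e:block} vary over intervals of length at most $2^{-n}$. Therefore $\Phi(x_i,y_i)$
is the sum of a function of $x'$, a function of $y'$, a function of $(x',y')$ bounded in
$C^\infty$, and $\theta2^nx'y'$, where
$\theta=2^{-N}\partial_x\partial_y\Phi(x_{i-1},y_{i+1})$. So the block \eqref{e:block} is
$\prec T_n^p$, with $\theta_0$ depending only on $\Theta$. For $i=1$ and $i=k$ we bound the
norm by the Hilbert--Schmidt norm, which is at most $2^{n_i/2}$. By Proposition~\ref{p:lin},
the norm of the whole matrix is at most $C_k2^{n-(k-2)r_0n+o(n)}$. It remains to take $k$
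large.
\end{proof}

The rest of the paper proves Proposition~\ref{p:lin}. Let
$$
r:=-\limsup_{n\to\infty}\frac1n\log_2\sup_p\|T_n^p\|,
$$
which is finite. We assume for a contradiction that $r<r_0$, and put $\phi:=\min(1,r_0-r)$.
By \eqref{e:w3},
\begin{equation}\label{e:rows}
\|T_n^p\|\le2^{-rn+o(n)},\qquad
\text{each row and column of $T_n^p$ has norm}\le2^{-(r+\phi)n+o(n)}.
\end{equation}
When Lemma~\ref{l:split} is applied to $T_N^p$, every block is a matrix $T_{n_i}^{p'}$ with the
same $\theta$, up to diagonal unitaries. Splitting off the first $m$ digits of $x$, we obtain
\begin{equation}\label{e:int}
\|\one_IT_n^p\|\le2^{-rn-\phi m+o(n)}\quad\text{for every interval $I$ of length }2^{-m},\ m\le n .
\end{equation}

For $q\ge4$, to be fixed in \S\ref{s:end}, define
$$
Z(n):=\sup_p\ \sup_{\emptyset\ne X\subset\DD_n}\frac{\|\one_XT_n^p\|_q^q}{\#X},\qquad
\zeta:=\limsup_{n\to\infty}\frac1n\log_2Z(n).
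$$
Taking $X=\DD_n$ shows that
\begin{equation}\label{e:zeta}
\zeta\ge-qr-1 .
\end{equation}

\subsection{Multiplying by a Fourier transform}

\begin{lemma}\label{l:mult}
For $h\in(0,1]$ and $C_1\ge1$ there is $c>0$ such that the following holds for large~$n$. Let
$\mu$ be a finitely supported probability measure on $[-C_12^n,C_12^n]$ which gives mass at
most $2^{-hn}$ to each unit interval. Let $y_0\in\mathbb R$ and
$\mathsf m(y)=\int e^{i\xi(y-y_0)}d\mu(\xi)$. Then $\|T_n^p\mathsf m\|\le2^{-(r+c)n}$ for all $p$.
\end{lemma}

\begin{proof}
Fix a large integer $K$ and put $m=\lfloor n/K\rfloor$. We use the $2^K$-adic trees on both
sides. For $\xi$, \emph{level $i$} refers to the splitting of intervals of length
$2^{(i+1)K}$. For $y$, \emph{level $j$} refers to the splitting of intervals of
length~$2^{-jK}$.

\smallskip\noindent
1. After a translation, $\mu$ lives on $[0,2^{(m+2)K})$. Suppose that its support meets at
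least $2^{hn/2}$ of the intervals $[l,l+1)$. By Lemma~\ref{l:pigeon}(1), at least
$2^{hn/2-m-2}$ of these form a homogeneous set. A homogeneous set with $b$ branching levels
has at most $2^{Kb+m+2}$ leaves. So for large $K$ it branches at a set of levels
$I\subset[0,m-2]$ with $\#I\ge hm/3$. At these levels keep two nonadjacent children of each
node, at the other levels keep one child, and take one point of $\supp\mu$ in each leaf. We
call such a set a \emph{binary tree with levels $I$}.

Subtract from $\mu$ the largest possible multiple of the uniform measure on this tree, and
repeat. The process stops with a remainder of mass at most $2^{-hn/2}$, whose contribution is
acceptable by \eqref{e:rows}. By the triangle inequality we may thus assume that $\mu$ is
uniform on a binary tree with levels~$I$.

\smallskip\noindent
2. Let $Y=\{y\in\DD_n:|\mathsf m(y)|\ge2^{-c'n}\}$, with $c'>0$ small depending on $K,h$. By
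Lemma~\ref{l:pigeon}(1), applied to the first $m$ levels, $Y$ is a union of at most $2^m(n+1)$
homogeneous sets~$Y_0$. We claim that each $Y_0$ branches at level $i+1$ for at most half of
the $i\in I$.

Otherwise we can choose such levels $i_1>\dots>i_k$, with gaps at least 5 and $k\ge hm/30$.
The measure $\mu$ is an average of uniform measures on binary trees with levels
$i_1,\dots,i_k$, obtained by keeping a random child at the other levels. Write one of these
trees as $\{\xi(\varepsilon)\}$, and take in $Y_0$ a binary tree $\{y(\varepsilon')\}$ with
levels $i_1+1,\dots,i_k+1$. Here $\varepsilon,\varepsilon'\in\{0,1\}^k$, and the $l$-th
coordinates record the choices at levels $i_l$ and $i_l+1$. Put
$$
\xi_l=\xi(\varepsilon_1,\dots,\varepsilon_l,0,\dots,0),\qquad
y_l=y(0,\dots,0,\varepsilon'_l,\dots,\varepsilon'_k).
$$
Apply \eqref{e:tel} to $\Phi(\xi,y)=\xi y$. The integrals are
$(\xi_k-\xi_l)(y_l-y_{l+1})$, and the two factors are at most $2^{(i_{l+1}+1)K}$ and
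$2^{-(i_l+1)K}$ in absolute value. So removing each integral costs $\exp(2^{-5K})$. What
remains of the matrix $2^{-k}e^{i\xi y}$ is a product of diagonal unitaries and $k$ direct sums
of $2\times2$ matrices. Up to diagonal unitaries, each of the latter is
$$
\frac12\begin{pmatrix}1&1\\1&e^{i\vartheta}\end{pmatrix},\qquad2^{-2K}\le|\vartheta|\le1,
$$
and has norm $\cos(\vartheta/4)$. Therefore the matrix $2^{-k}e^{i\xi y}$ has norm at most
$\varrho^k$, where $\varrho=\exp(2^{-5K})\cos(2^{-2K-2})<1$. So the root mean square of
$|\mathsf m|$ over the points $y(\varepsilon')$ is at most $\varrho^{hm/30}$. For small $c'$ this
contradicts $y(\varepsilon')\in Y$, and the claim is proved.

\smallskip\noindent
3. Apply Lemma~\ref{l:split} with a first block of length $n-mK$ and $m$ blocks of length $K$.
Restricting $y$ to $Y_0$ restricts the columns of each block \eqref{e:block} to the children of
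one node. By the claim, at least $hm/6$ of the factors then have at most two columns in each
block. By \eqref{e:rows},
$$
\|T_n^p\one_{Y_0}\|\le C_K\,2^{(-r-\phi h/6+\epsilon_K)n},
$$
where $\epsilon_K\to0$ as $K\to\infty$; the factor $C^m$ is included in $\epsilon_K$. Summing over
$Y_0$ gives $\|T_n^p\one_Y\|\le2^{-(r+\phi h/7)n}$ for large $K$. Since $|\mathsf m|\le1$
everywhere and $|\mathsf m|<2^{-c'n}$ outside~$Y$, the lemma follows.
\end{proof}

\subsection{The gain from shearing}

For $\mathbf d=(d_1,d_2)\in\mathbb R^2$, define the sheared matrix
$$
T^{p,\mathbf d}(x,y):=T_{2n}^p(x,y)\,e^{i\pi_{\mathbf d}(x)y},\qquad
\pi_{\mathbf d}(x):=d_1x+d_2x^2 .
$$
Here $y\in\DD_{2n}$, and we allow all $x\in2^{-2n}\mathbb Z\cap[-1,2)$.

\begin{lemma}\label{l:shear}
For $h\in(0,1]$ and $C_1\ge1$ there are $c>0$ and $q_0$ such that the following holds for each
$q\ge q_0$ and all large $n$. Let $\mathbf d$ be a random variable with finitely many values in
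$[-C_12^n,C_12^n]^2$, which lies in each unit square with probability at most $2^{-hn}$. Then
for every $p$ and every set of rows $U$,
$$
\mathbb E\,\|\one_UT^{p,\mathbf d}\|_q^q\le2^{(2\zeta-c)n}\,\#U .
$$
\end{lemma}

\begin{proof}
1. Translating $x$ by $\pm1$ changes $\omega$, multiplies the columns by phases, and applies a
fixed invertible linear map to $\mathbf d$. So after adjusting $h$ and $C_1$ we may assume that
$\emptyset\ne U\subset\DD_{2n}$. We have
$$
\pi_{\mathbf d}(x)y=\pi_{\mathbf d}(x^{[n]})y^{[n]}
+\big(\pi_{\mathbf d}(x)-\pi_{\mathbf d}(x^{[n]})\big)y
+2^{-n}\pi_{\mathbf d}(x^{[n]})\cdot2^n(y-y^{[n]}),
$$
and each of the last two terms is a bounded function of $x$ times a bounded function of~$y$.
By Lemma~\ref{l:split},
$$
\one_UT^{p,\mathbf d}\prec AD_{\mathbf d}B,\qquad
D_{\mathbf d}(x,y)=D_0(x,y)e^{i\pi_{\mathbf d}(x)y}\quad(x,y\in\DD_n).
$$
Here $A$, $B$ and the diagonal unitary $D_0$ do not depend on $\mathbf d$. Each $B_y$ is a
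matrix $T_n^{p'}$, and each $A_x$ is such a matrix with its rows restricted to one fiber
of~$U$. Thus $\sum_x\|A_x\|_q^q\le Z(n)\#U$.

Apply Lemma~\ref{l:prod} with $Z=Z(n)$, and use \eqref{e:q4}. It suffices to show, for each
quadruple $(\sigma,\sigma',P,Q)$ and some $c'>0$ independent of $q$, that
\begin{equation}\label{e:goal}
(\sigma\sigma')^q\,\mathbb E\|PD_{\mathbf d}Q\|_4^4\le2^{(2\zeta-c')n+o(n)}\#U .
\end{equation}
We already know that
\begin{equation}\label{e:known}
(\sigma\sigma')^q\tr(PQ)\le2^{2\zeta n+o(n)}\#U .
\end{equation}

\smallskip\noindent
2. Fix $x\in\DD_n$ and put $h_1=\phi h/16$. Call $x'\in\DD_n$ \emph{bad} if
$\pi_{\mathbf d}(x)-\pi_{\mathbf d}(x')$ lies in some unit interval with probability greater
than $2^{-h_1n}$. Let $\mathbf d'$ be an independent copy of $\mathbf d$. For bad $x'$, the
inequality
\begin{equation}\label{e:sub}
|\pi_{\mathbf d-\mathbf d'}(x)-\pi_{\mathbf d-\mathbf d'}(x')|\le1
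\end{equation}
holds with probability at least $2^{-2h_1n}$. Outside an event of probability $O(2^{-hn/2})$ we
have $|\mathbf d-\mathbf d'|\ge2^{hn/4}$. In that case the solutions $x'\in[0,1]$ of
\eqref{e:sub} form at most two intervals, each of length $O(2^{-hn/8})$. By double counting, the
bad points are covered by $O(2^{2h_1n})$ intervals of length $2^{-hn/8}$. So \eqref{e:int} gives
\begin{equation}\label{e:bad}
\|\one_{\rm bad}T_n^{p'}\|\le2^{-(r+c_1)n}\quad\text{for all }p',
\end{equation}
for any fixed $c_1<\phi h/16$. If $x'$ is not bad, then Lemma~\ref{l:mult} applies to the
function
$$
\mathsf m_{x,x',y}(y'):=\mathbb E\,e^{i(\pi_{\mathbf d}(x)-\pi_{\mathbf d}(x'))(y-y')} .
$$
After decreasing $c_1>0$, which does not depend on $q$, we get
\begin{equation}\label{e:good}
\|T_n^{p'}\mathsf m_{x,x',y}\|\le2^{-(r+c_1)n}\quad\text{for all }p',y .
\end{equation}

\smallskip\noindent
3. Put $q_0=\max(4,10/c_1)$. Both $\sigma$ and $\sigma'$ are at most $2^{-rn+o(n)}$. Suppose that
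one of them is at most $2^{-(r+c_1/2)n}$. Since $\|PD_{\mathbf d}Q\|_4^4\le2^{2n}$,
\eqref{e:zeta} shows that the left side of \eqref{e:goal} is at most
$$
2^{(-2qr-qc_1/2+2)n+o(n)}\le2^{(2\zeta-1)n+o(n)},
$$
as required.

So assume that both exceed $2^{-(r+c_1/2)n}$. Expanding the trace of
$(PD_{\mathbf d}QD_{\mathbf d}^*)^2$ gives
$$
\mathbb E\|PD_{\mathbf d}Q\|_4^4\le\sum_{x,x',y,y'}
|P_x(y,y')Q_y(x,x')\mathsf m_{x,x',y}(y')|\cdot|P_{x'}(y,y')Q_{y'}(x,x')| .
$$
We use Cauchy--Schwarz. The squares of the second factor sum to $\tr(PQ)$, as we see by summing
in $x,y$ first. For the first factor, fix $x,y$. By Lemma~\ref{l:prod}(3), \eqref{e:bad} and
\eqref{e:good},
\begin{align*}
\sum_{x'\text{ bad}}|Q_y(x,x')|^2&\le4\cdot2^{-c_1n}Q_y(x,x),\\
\sum_{y'}|P_x(y,y')\mathsf m_{x,x',y}(y')|^2&\le4\cdot2^{-c_1n}P_x(y,y)
\quad\text{if $x'$ is not bad}.
\end{align*}
So the squares of the first factor sum to at most $8\cdot2^{-c_1n}\tr(PQ)$. Hence
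$\mathbb E\|PD_{\mathbf d}Q\|_4^4\le3\cdot2^{-c_1n/2}\tr(PQ)$, and \eqref{e:goal} follows
from~\eqref{e:known}.
\end{proof}

\subsection{Coordinates on the space of horocycles}

Let $\kappa_{c,d}(x)=e^dx/(1+cx)$ and $u_b(x)=x+b$. The maps $\kappa_{c,d}$ form the stabilizer
of $0$ in $G$. Since $\Gamma\backslash G$ is compact, there is a finite set $\Sigma\subset G$
such that every coset in $\Gamma\backslash G$ contains an element
$$
\varsigma\,\kappa_{c,d}\,u_b,\qquad\varsigma\in\Sigma,\quad|b|,|c|,|d|\le\tfrac1{10}.
$$
We fix one such element in each coset. The parameters $\varsigma,c,d$ specify a horocycle with
an affine coordinate, and $b$ specifies a point on it.

Fix $\omega\in G$. For $x\in\DD_N$, let $\varsigma,c,d,b$ be the parameters of
$\Gamma\omega\cdot(x^{[k]},k)$, and define
$$
L_k(m):=\big(\varsigma,\lfloor2^mc\rfloor,\lfloor2^md\rfloor\big),\qquad
V_k(\ell):=\big\lfloor2^\ell\kappa_{c,d}(b+x')\big\rfloor,
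$$
where $x'=2^k(x^{[k+\ell]}-x^{[k]})$. Thus $L_k(m)$ records the horocycle reached after $k$
digits, to precision $2^{-m}$, and is a function of $x^{[k]}$. The number $V_k(\ell)$ records
the next $\ell$ digits in a coordinate shared by all nearby horocycles, and is a function
of~$x^{[k+\ell]}$.

\begin{lemma}\label{l:label}
For large $m$ the following holds.
\begin{enumerate}
\item Given $L_k(m)$ and $V_k(\ell)$, there are $O(1)$ possible values of $L_{k+\ell}(m)$. Given
in addition $V_{k+\ell}(\ell')$, there are $O(1)$ possible values of $V_k(\ell+\ell')$.
\item Given $x^{[k-m]}$ and $L_k(m)$, there are $O(1)$ possible values of $x^{[k]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following consequence of cocompactness: for $g,g'\in G$, there are $O(1)$ elements
$\gamma\in\Gamma$ for which $g\gamma g'$ lies in a given compact set.

(1) The element $g=(\varsigma\kappa_{c,d}u_b)\cdot(x',\ell)$ lies in the coset
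$\Gamma\omega\cdot(x^{[k+\ell]},k+\ell)$. Let $g_1,g_2$ come from two points with the same
$L_k(m)$ and $V_k(\ell)$. Then
$$
g_1^{-1}g_2(\xi)=2^\ell\big(\kappa(b_2+2^{-\ell}\xi)-b_1\big),
$$
where $\kappa$ is within $O(2^{-m})$ of the identity, $b_1,b_2$ are bounded, and
$\kappa(b_2)=b_1+O(2^{-\ell})$. So $g_1^{-1}g_2$ is within $O(2^{-m})$ of a bounded translation.

Write $g=\gamma\varsigma'\kappa_{c',d'}u_{b'}$ with the chosen parameters. By the above, there
are $O(1)$ possible pairs $(\gamma,\varsigma')$. If $g_1,g_2$ share this pair, then
$\kappa_{c'_1,d'_1}^{-1}\kappa_{c'_2,d'_2}$ is within $O(2^{-m})$ of a translation. Since it
fixes~0, it is within $O(2^{-m})$ of the identity. This gives the first claim. For the second,
the map $\varsigma^{-1}\gamma\varsigma'$ sends the point recorded by $V_{k+\ell}(\ell')$ to the
point recorded by $V_k(\ell+\ell')$, and its derivative on $[-1,2]$ is $O(2^{-\ell})$.

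(2) Put $g=\omega\cdot(x^{[k-m]},k-m)$ and $x'=2^{k-m}(x^{[k]}-x^{[k-m]})\in\DD_m$. Then
$g\cdot(x',m)=\gamma\varsigma\kappa_{c,d}u_b$ for some $\gamma\in\Gamma$. Let $c_0,d_0$ be the
roundings of $c,d$ given by $L_k(m)$, and put $g'(\xi)=\varsigma\kappa_{c_0,d_0}(2^m\xi)$. Then
$$
u_{x'}=g^{-1}\gamma g'\,\kappa_{c',d'}\,u_{2^{-m}b}\quad\text{with }c',d'=O(1).
$$
So $g^{-1}\gamma g'$ is bounded, and there are $O(1)$ choices of $\gamma$. For each of them,
evaluating at 0 determines $x'$ up to $O(2^{-m})$.
\end{proof}

\subsection{End of the proof}\label{s:end}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
Apply Lemma~\ref{l:shear} with $h=\phi/3$ and $C_1=10\theta_0$, and denote the resulting constants
by $c_*$ and $q_0$. Fix $q\ge\max(q_0,2/\phi)$, and fix an integer $J$ which is large depending
on $\phi$ and~$c_*$.

\smallskip\noindent
1. Call a sequence of triples $(N,p,X)$, with $N\to\infty$ and $\emptyset\ne X\subset\DD_N$,
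\emph{extremal} if
$$
\|\one_XT_N^p\|_q^q\ge2^{\zeta N-o(N)}\#X .
$$
Such sequences exist by the definition of $\zeta$. Let $h_*$ be the infimum of
$\liminf N^{-1}\log_2\#X$ over all of them. By \eqref{e:rows},
$$
\|\one_XT_N^p\|_q^q\le\#X\,\big((\#X)^{1/2}2^{-(r+\phi)N+o(N)}\big)^q .
$$
With \eqref{e:zeta}, this shows that $h_*\ge2(\phi-1/q)\ge\phi$. By a diagonal argument there is
an extremal sequence with $\#X=2^{h_*N+o(N)}$. We fix it, and write $p=(\omega,\omega',\theta)$.

Put $n_0=\lfloor2^{-J-4}N\rfloor$. Consider the partitions of $X$ given by $x^{[k]}$, by $L_k(m)$
and by $(L_k(m),V_k(\ell))$, where $k,m,\ell\le N$ are multiples of $n_0$ and $k+\ell\le N$. Their
number depends only on~$J$. Split $X$ by Lemma~\ref{l:pigeon}(2). By the triangle inequality, one
of the pieces is again extremal, and its size is $2^{h_*N+o(N)}$ by the minimality of $h_*$. We
replace $X$ by this piece.

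From now on $x$ is a uniformly random element of $X$, and $\ent$ is Shannon entropy in base~2.
If one of the above random variables has entropy $E$, then each of its values has probability
$2^{-E+o(N)}$.

\smallskip\noindent
2. Let $X^{[k]}=\{x^{[k]}:x\in X\}$, and for $\mathbf x\in X^{[k]}$ let $X(\mathbf x)\subset\DD_{N-k}$
be the set of its continuations. We claim that for each multiple $k$ of $n_0$ in $[N/8,3N/4]$
there is $\omega''\in G$ such that
\begin{equation}\label{e:prefix}
\#X^{[k]}=2^{h_*k+o(N)},\qquad
\big\|\one_{X^{[k]}}T_k^{(\omega,\omega'',\theta)}\big\|_q^q\ge2^{\zeta k-o(N)}\#X^{[k]} .
\end{equation}
Indeed, split $N=k+(N-k)$ by Lemma~\ref{l:split} and apply \eqref{e:prod}. We get
$2^{\zeta N-o(N)}\le Z_1Z_2$, where
$$
Z_1=\sup_{\omega'',\ X'\subset X^{[k]}}\frac{\|\one_{X'}T_k^{(\omega,\omega'',\theta)}\|_q^q}{\#X'},
\qquad
Z_2=\max_{\mathbf x}\frac{\|\one_{X(\mathbf x)}T_{N-k}^{(\omega\cdot(\mathbf x,k),\omega',\theta)}\|_q^q}
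{\#X(\mathbf x)} .
$$
Since $Z_1\le Z(k)$ and $Z_2\le Z(N-k)$, near maximizers for $Z_1$ and for $Z_2$ both form
extremal sequences. Therefore they satisfy $\#X'\ge2^{h_*k-o(N)}$ and
$\#X(\mathbf x)\ge2^{h_*(N-k)-o(N)}$. On the other hand,
$\#X^{[k]}\cdot\#X(\mathbf x)=2^{h_*N+o(N)}$. So both $X'$ and $X^{[k]}$ have size
$2^{h_*k+o(N)}$. Adding rows cannot decrease a Schatten norm, and \eqref{e:prefix} follows.

\smallskip\noindent
3. We now choose a position and a scale. Put $n_j=2^jn_0$ and
$E_k(\ell,m):=\ent(V_k(\ell)\mid L_k(m))$. Let $k$ be uniform among the numbers $in_0$ with
$2^{J+2}\le i<2^{J+3}$. Independently, let $n$ be uniform among $n_0,\dots,n_{J-1}$. We claim that
for large $N$, with positive probability,
\begin{align}
\label{e:fresh}
\ent\big(L_k(2n)\mid L_k(n)\big)&\ge\tfrac12\phi n,\\
\label{e:indep}
E_k(2n,n)-E_k(2n,2n)&\le\tfrac12c_*n .
\end{align}
In words, the fine digits of the horocycle are random, but they say little about the next $2n$
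digits of~$x$.

By Lemma~\ref{l:label}(2) and \eqref{e:prefix}, the numbers $\alpha_j=\ent(L_k(n_j))/n_j$,
$0\le j\le J$, lie in $[\phi-o(1),2+o(1)]$. The left side of \eqref{e:fresh} for $n=n_j$ equals
$(2\alpha_{j+1}-\alpha_j)n$, and it is at most $2n$. Since
$$
\sum_{j<J}(2\alpha_{j+1}-\alpha_j)\ge J\phi-2-o(1),
$$
the event \eqref{e:fresh} has probability at least $\phi/8$ when $J$ is large.

By Lemma~\ref{l:label}(1) and the chain rule,
$$
E_k(4n,2n)\le E_k(2n,2n)+E_{k+2n}(2n,2n)+O(1).
$$
Put $e_j=\mathbb E_kE_k(2n_j,n_j)/(2n_j)\in[0,1+o(1)]$. Shifting $k$ by $2n_j$ changes its law
by $2^{j-J-1}$ in total variation. Hence
$$
\mathbb E_k\,\frac{E_k(2n_j,n_j)-E_k(2n_j,2n_j)}{2n_j}\le e_j-e_{j+1}+2^{j-J-1}+o(1).
$$
The right sides sum over $j<J$ to at most~2. The left side of \eqref{e:indep} is nonnegative, so
by Markov's inequality \eqref{e:indep} fails with probability at most $8/(c_*J)$. This proves the
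claim. We fix $k$ and $n$ satisfying \eqref{e:fresh} and \eqref{e:indep}. Note that $n\asymp N$.

\smallskip\noindent
4. Let $\omega''$ be given by \eqref{e:prefix} at depth $k+2n$. For $\mathbf x\in X^{[k]}$ let
$A_{\mathbf x}$ be the matrix $T_{2n}^{(\omega\cdot(\mathbf x,k),\omega'',\theta)}$, restricted to
the rows $x'$ with $\mathbf x+2^{-k}x'\in X^{[k+2n]}$. We compare these matrices with shears of a
single matrix.

Fix a value $\Lambda_0$ of $L_k(n)$. Let $\varsigma,c_0,d_0$ be the corresponding rounded
parameters, and put $p_0=(\varsigma\kappa_{c_0,d_0},\omega'',\theta)$. To each value $V$ of
$V_k(2n)$ which occurs together with $\Lambda_0$, assign a point $\hat x\in2^{-2n}\mathbb Z$
nearest to $\kappa_{c_0,d_0}^{-1}(2^{-2n}V)$. Let $U\subset[-1,2)$ be the set of these points. Then
\begin{equation}\label{e:U}
\#U\le2^{E_k(2n,n)+o(N)} .
\end{equation}

Let $\Lambda$ be a value of $L_k(2n)$ refining $\Lambda_0$, with rounded parameters $c_0+c'$ and
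$d_0+d'$, so that $|c'|,|d'|\le2^{-n}$. Let $\mathbf x$ have this value of $L_k(2n)$, with exact
parameters $c,d,b$. Each row $x'$ of $A_{\mathbf x}$ determines a point $\hat x\in U$, and the map
$x'\mapsto\hat x$ is $O(1)$-to-one. Let $U(\mathbf x)$ be its image. From
$1/\kappa_{c,d}(\xi)=e^{-d}(1/\xi+c)$ we compute
\begin{equation}\label{e:shear}
b+x'=\kappa_{c,d}^{-1}\kappa_{c_0,d_0}(\hat x)+O(2^{-2n})
=\hat x-d'\hat x+(c'-c_0d')\hat x^2+O(2^{-2n}).
\end{equation}
Define
$$
\mathbf d(\Lambda):=\theta2^{2n}(-d',\ c'-c_0d').
$$
By \eqref{e:w2} and \eqref{e:shear}, $A_{\mathbf x}$ is $\prec$ the matrix
$(T^{p_0,\mathbf d(\Lambda)}(\hat x,y))_{x',y}$; the translation $b$ only multiplies the columns
by phases. Let $S_\Lambda=(\one_UT^{p_0,\mathbf d(\Lambda)})(\one_UT^{p_0,\mathbf d(\Lambda)})^*$.
Jensen's inequality gives $\tr(\Pi S\Pi)^{q/2}\le\tr(\Pi S^{q/2})$ for $S\ge0$ and any orthogonal
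projection~$\Pi$. Therefore
\begin{equation}\label{e:jensen}
\|A_{\mathbf x}\|_q^q\lesssim\big\|\one_{U(\mathbf x)}T^{p_0,\mathbf d(\Lambda)}\big\|_q^q
\le\sum_{\hat x\in U(\mathbf x)}S_\Lambda^{q/2}(\hat x,\hat x).
\end{equation}

\smallskip\noindent
5. Each $\hat x\in U$ comes from $O(1)$ values of $V$. By the last sentence of Step~1, the number
of $\mathbf x$ with $L_k(2n)=\Lambda$ and $\hat x\in U(\mathbf x)$ is thus at most
$$
\mathbb P(\Lambda)\,2^{-E_k(2n,2n)+o(N)}\,\#X^{[k+2n]} .
$$
Summing \eqref{e:jensen} over $\mathbf x$ gives
$$
\sum_{\mathbf x\in X^{[k]}}\|A_{\mathbf x}\|_q^q\le
2^{-E_k(2n,2n)+o(N)}\,\#X^{[k+2n]}\ \mathbb E\,\big\|\one_UT^{p_0,\mathbf d(\Lambda)}\big\|_q^q,
$$
where now $\Lambda=L_k(2n)$ is random.

Condition on $\Lambda_0$, which fixes $U$ and $p_0$. By \eqref{e:fresh}, each value of $\Lambda$
has conditional probability at most $2^{-\phi n/2+o(N)}$. Each unit square contains
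$\mathbf d(\Lambda)$ for $O(1)$ values of $\Lambda$. So Lemma~\ref{l:shear} applies. Together with
\eqref{e:U} and \eqref{e:indep} it yields
$$
\sum_{\mathbf x\in X^{[k]}}\|A_{\mathbf x}\|_q^q\le2^{2\zeta n-c_*n/2+o(N)}\,\#X^{[k+2n]} .
$$
Finally, split $k+2n$ into $k$ and $2n$ by Lemma~\ref{l:split}, and apply \eqref{e:prod} with
$Z=Z(k)$. We obtain
$$
\big\|\one_{X^{[k+2n]}}T_{k+2n}^{(\omega,\omega'',\theta)}\big\|_q^q
\le2^{\zeta(k+2n)-c_*n/2+o(N)}\,\#X^{[k+2n]} .
$$
Since $n\asymp N$, this contradicts \eqref{e:prefix}. Hence $r\ge r_0$.
\end{proof}

\end{document}
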